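\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\K}{\mathbf K}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\Ga}{\mathbf G_a}
\newcommand{\calo}{\mathcal O}
\newcommand{\cale}{\mathcal E}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}

\title{Artin--Mazur--Milne duality for arbitrary arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\paragraph{Abstract.} We prove a duality theorem for the fppf cohomology with
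compact support of any separated scheme of finite type over $\Z$. The
coefficients are a finite flat commutative group scheme or, more generally, the
derived reduction modulo $n$ of any flat commutative group scheme of finite type.
Nothing is assumed on the dimension, the singularities or the residue
characteristics. The proof also shows that the cohomology groups are finite when
the scheme is proper.

\paragraph{AMS codes:} 14F20, 11G25, 14L15.

\paragraph{Keywords:} fppf cohomology, arithmetic duality, relatively perfect site.

\section{Introduction}

Let $B$ be the spectrum of the ring of integers of a number field, or a smooth,
projective, geometrically integral curve over a finite field. For a non empty
open subset $U\subset B$ and a finite flat commutative $U$-group scheme $N$ with
Cartier dual $N^D$, the \emph{Artin--Mazur--Milne Theorem} says that
\begin{equation}\label{amm}
H^r_c(U,N)\times H^{3-r}(U,N^D)\to \Q/\Z
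\end{equation}
is a perfect pairing between a profinite group and a discrete group. It goes back
to \cite{Maz}, \cite{AM} and \cite[Chap.~III]{Mi}, and Demarche and Harari gave a
full proof in \cite{DH}.

In this statement the base has dimension one, it is regular, and the coefficients
are finite. For \'etale sheaves much more is known: Geisser \cite{Ge} proved a
duality on singular schemes of any dimension. On a proper scheme his theorem can
be applied to the \'etale direct image of a flat sheaf. It then gives no
finiteness, and on a non proper scheme it does not concern the group $H^r_c$ of
(\ref{amm}), which is defined by completing along the boundary. In characteristic
$p$, Kato \cite{K1,K2} proved a duality for complexes built from coherent sheaves
on the relatively perfect site (see also \cite{BR}). In mixed characteristic,
there are dualities for Tate twists on semistable or smooth schemes, due to Sato
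\cite{Sa} and to Kato and Suzuki \cite{KS}.

For flat group schemes, Suzuki \cite{Su} and Rosengarten \cite{Ro} treat groups
of positive dimension over smooth curves and their function fields. Madapusi and
Mondal \cite{MM} express the cohomology of finite flat group schemes through
prismatic $F$-gauges, with applications to smooth proper morphisms. The closest
work on singular schemes is that of Bragg and Olsson \cite{BO}. They prove that
$H^r(X,N)$ is finite when $X$ is projective over a finite field, and they define
flat cohomology with compact support over a field of characteristic $p$. They
leave open the general proper case, the general independence of the
compactification, mixed characteristic, and duality.

\smallskip

We remove the three restrictions simultaneously. The Cartier dual cannot be kept
on a singular scheme. Indeed, for the cuspidal cubic $C$ over $\F_p$, the group
$H^1(C,\Z/p)$ has order $p$, whereas $H^2(C,\mu_p)$ contains
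$\mathrm{Pic}(C)/p$, which has order $p^2$. What does generalize is the form that
Artin and Verdier gave to their theorem, with Ext groups into a fixed complex.
Below, $\Q/\Z(d)$ is the syntomic Tate twist, and Ext groups are taken on a
mixed characteristic version of Kato's site, defined at the end of this
introduction. The functors $H^r_c$ and $g_!$ are defined in section~\ref{sec:c}.

\begin{theo}\label{main}
Let $X$ be a separated $B$-scheme of finite type, $G$ a flat commutative
$X$-group scheme of finite type, and $n\geq1$. Let $N$ be the cone $G/n$ of
multiplication by $n$ on $G$, or $G$ itself if $nG=0$.
\begin{enumerate}
\item The groups $H^r_c(X,N)$ do not depend on a compactification of $X$, and they
carry a natural profinite topology. They vanish for $r>2\dim X+1$. They are finite
if $X\otimes\F_p$ is proper over $\F_p$ for every prime $p$ dividing $n$.
\item Let $P$ be an open subscheme of $\mathbf P^{d-1}_B$, with $d\geq1$, and let
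$g:X\to P$ be any $B$-morphism. For every $r\in\Z$, the Yoneda pairing
$$H^r_c(X,N)\times \Ext^{2d+1-r}_P(g_!N,\Q/\Z(d))\to\Q/\Z$$
is a perfect duality between this profinite group and the discrete Ext group.
\end{enumerate}
\end{theo}

The scheme $X$ need not be reduced or flat over $B$, and $G$ need not be affine,
smooth or separated. One can always take $P=B$. If $X$ is quasi-projective, one
can also take for $g$ a closed immersion. Then $g_!=g_*$ has a right adjoint
$Rg^!$, and the pairing reads
$$H^r_c(X,N)\times\Ext^{1-r}_X(N,\mathcal K_X)\to\Q/\Z,\qquad
\mathcal K_X:=Rg^!\,\Q/\Z(d)[2d].$$
For $X=P=U$ and $N$ finite flat, we show in the appendix that our pairing is
(\ref{amm}). That identification uses the theorem of \cite{DH}, so we do not
claim a new proof of it. The proof of Theorem~\ref{main} does not use it.

\smallskip

There are two main difficulties.
\begin{itemize}
\item A filtration of the generic fiber of $G$ does not in general extend to a
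filtration by flat subgroups, and flat cohomology is sensitive to nilpotents.
We show nevertheless that, on the relatively perfect site, $G/n$ is built in
finitely many steps from torsion coherent sheaves and constructible sheaves
(Theorem~\ref{structure}). This is the main new ingredient. The point is that the
sections of $G$ vanishing to high order along a closed subset $Z$ depend only
on the restriction of $G$ to $X\setminus Z$.
\item The group $G$ is not given on a compactification of $X$. Following
\cite{Mi}, \cite{DH} and \cite{BO}, we use completions along the boundary.
Theorem~\ref{structure} reduces their study to \'etale cohomology and to
Deligne's coherent cohomology with compact support \cite{De}.
\end{itemize}

Section~\ref{sec:c} introduces cohomology with compact support, and
section~\ref{sec:s} proves Theorem~\ref{structure}. The first part of
Theorem~\ref{main} is completed in section~\ref{sec:t}. The second part is proved
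in section~\ref{sec:f} for function fields and in section~\ref{sec:n} for number
fields, using Kato's computation of Ext groups \cite{K1} and the method of
\cite{KS}.

\bigskip

{\bf Notation.} An \emph{arithmetic scheme} is a separated scheme $X$ of finite
type over $\Z$. We put $X_p=X\otimes\F_p$. All groups are commutative, and an
\emph{algebraic group} over a field is any group scheme of finite type. We only
consider schemes of cardinality less than a fixed uncountable strong limit
cardinal.

A morphism of $\F_p$-schemes is \emph{relatively perfect} if its relative
Frobenius is an isomorphism. Let $X_{\rm rp}$ be the category of flat $X$-schemes
$Y$ such that $Y_p\to X_p$ is relatively perfect for every prime $p$, with the
\'etale topology. Let $D(X)$ be the bounded below derived $\infty$-category of
abelian sheaves on $X_{\rm rp}$, and $\Ext_X$ its Ext groups. We view $F\in D(X)$
as the sheaf of complexes $Y\mapsto R\Gamma(Y,F)$. Cones and fibers are thus
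functorial, and $F/n$ is the cone of $n$ on $F$.

Let $X_{\rm fl}$ be the category of all flat $X$-schemes, with the fppf topology.
A sheaf $A$ on $X_{\rm fl}$ defines $\un A\in D(X)$ by
$R\Gamma(Y,\un A)=R\Gamma_{\rm fppf}(Y,A)$. In Theorem~\ref{main}, $N$ stands for
$\un G/n$ or $\un G$. Coherent sheaves and \'etale sheaves on $X$ define objects
of $D(X)$ by pullback. For $f:X'\to X$ we have
$R\Gamma(Y,Rf_*F)=R\Gamma(Y\times_XX',F)$. If $f$ is proper, this is the usual
$Rf_*$ on coherent sheaves and on torsion \'etale sheaves, by flat and proper base
change.

We write $\Z/n(i)$ for the syntomic complexes of Bhatt and Lurie, and
$\Q/\Z(i)=\varinjlim\Z/n(i)$. They are \'etale sheaves of complexes on all
schemes, and lie in $D(X)$ when $X$ is regular. We use the following facts
(\cite[\S8.4 and Th.~9.1.1]{BL}, \cite[\S1]{BM2}).
\begin{enumerate}
\item[(S1)] They commute with filtered colimits of rings and satisfy the projective
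bundle formula. One has $\Z/n(1)=\un{\mu_n}$, and $\Z/n(i)=\mu_n^{\otimes i}$
where $n$ is invertible.
\item[(S2)] On a $p$-torsion free ring, the cohomology of $\Z/p^s(i)$ with support
in $\{p=0\}$ depends only on the $p$-adic completion.
\item[(S3)] On smooth $\F_p$-schemes, $\Z/p(i)=\nu(i)[-i]$, where
$\nu(i)=\Omega^i_{\log}$.
\end{enumerate}

\section{Cohomology with compact support}\label{sec:c}

Let $X$ be an arithmetic scheme. An object of $D(X)$ is \emph{$n$-admissible} if
it lies in the thick subcategory (closed under shifts, cones and direct factors)
generated by the following objects, for the primes $p$ dividing $n$:
\begin{enumerate}
\item[(C)] coherent sheaves killed by $p$;
\item[(E)] constructible \'etale $\F_p$-sheaves on $X[1/p]$, extended by zero to $X$.
\end{enumerate}
It is \emph{admissible} if it is $n$-admissible for some $n$. An admissible
object is killed by a positive integer. Note that morphisms in $D(X)$ between
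coherent sheaves need not be $\calo_X$-linear.

Let $u:X\to\ov X$ be an open immersion of arithmetic schemes, and $I$ a coherent
ideal defining $Z=\ov X\setminus X$. The affine objects $Y=\spec A$ of
$\ov X_{\rm rp}$ that lie over an affine open subset $\spec R$ form a basis of the
site. Let $\widehat Y=\spec\widehat A$, where $\widehat A$ is the $I$-adic
completion. By \cite[Tag 0912]{SP}, $\widehat A$ is flat over $R$, and
$M\otimes_R\widehat A$ is the completion of $M\otimes_RA$ for every finite
$R$-module $M$. Applying this to $R/p$ and to its direct image under Frobenius,
we see that $\widehat Y$ belongs to $\ov X_{\rm rp}$. For $F\in D(X)$, let
$u_!F\in D(\ov X)$ be the sheaf associated with
$$Y\mapsto\fib\big(R\Gamma(Y\times_{\ov X}X,F)\to
R\Gamma(\widehat Y\times_{\ov X}X,F)\big).$$
By Nagata's theorem, a morphism $g$ of arithmetic schemes factors as
$\ov g\circ u$ with $\ov g$ proper. We put $g_!=R\ov g_*\circ u_!$. If $\ov X$ is
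proper over $\Z$, we put
\begin{equation}\label{defc}
R\Gamma_c(X,F)=\fib\Big(R\Gamma(\ov X,u_!F)\to
R\widehat\Gamma\big(\mathrm{Gal}(\mathbf C/\mathbf R),
R\Gamma(\ov X\otimes_\Z\mathbf C,u_!F)\big)\Big),
\end{equation}
where $R\widehat\Gamma$ is Tate cohomology. The groups $H^r_c(X,F)$ are the
cohomology groups of this complex.

\begin{prop}\label{compact}
\hfill
\begin{enumerate}
\item For $\ov F\in D(\ov X)$ admissible, $u_!(\ov F|_X)$ is given by
$Y\mapsto\fib(R\Gamma(Y,\ov F)\to R\Gamma(\widehat Y,\ov F))$. In particular there
is a natural map $u_!(\ov F|_X)\to\ov F$, which is the identity over $X$.
\item For $L$ of type {\rm(E)}, $u_!L$ is the usual extension by zero. For $M$ of
type {\rm(C)}, and any extension $\ov M$ of type {\rm(C)} to $\ov X$, one has
$u_!M=R\varprojlim_m I^m\ov M$.
\item For $F$ admissible, $g_!F$ and $R\Gamma_c(X,F)$ do not depend on the
compactification.
\item For $U\subset B$ open and $N$ finite flat over $U$, $H^r_c(U,\un N)$ is the
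group $H^r_c(U,N)$ of \cite[\S2]{DH}.
\end{enumerate}
\end{prop}

\begin{proof}
1 and 2. We claim that $R\Gamma_Z(Y,\ov F)\to R\Gamma_Z(\widehat Y,\ov F)$ is an
isomorphism for $\ov F$ admissible. It is enough to treat the generators. In type
(C), the map is $R\Gamma_I(\ov M)\otimes_RA\to R\Gamma_I(\ov M)\otimes_R\widehat A$.
It is an isomorphism because $A$ and $\widehat A$ are flat and agree modulo every
$I^m$. In type (E), the claim is formal gluing for \'etale cohomology
\cite[Th.~5.4 and 6.4]{BM1}.

Hence the presheaf defining $u_!(\ov F|_X)$ is the one displayed in 1. For $\ov M$
of type (C), its value on $Y$ is $R\varprojlim(I^m\ov M\otimes_RA)$. For $\ov L$
of type (E), we have $R\Gamma(\widehat Y,\ov L)=R\Gamma(Y_Z,\ov L)$ by Gabber's
theorem \cite{Ga}, so its value is the cohomology of the extension by zero of
$\ov L|_X$. In both cases the presheaf is already a sheaf, so the same holds for
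all admissible $\ov F$.

3. Two compactifications are dominated by the closure of $X$ in their product. So
let $u':X\to\ov X'$ be a second one, with a proper map $\pi:\ov X'\to\ov X$ such
that $\pi^{-1}(X)=X$. Functoriality of completion gives a natural map
$u_!F\to R\pi_*u'_!F$. In type (E) it is an isomorphism by proper base change. In
type (C) it is the limit of the maps $I^m\ov M\to R\pi_*(I^m\pi^*\ov M)$, which
form an isomorphism of pro-objects \cite[Prop.~5]{De}. So it is an isomorphism for
all admissible $F$.

4. Take $\ov X=B$. For $Y$ affine and \'etale over $B$, the scheme
$\widehat Y\times_BU$ is the disjoint union of the spectra of the complete local
fields at the points of $Y_Z$. So $R\Gamma(B,u_!\un N)$ is the fiber of
$R\Gamma(U,N)\to\bigoplus_{v\in Z}R\Gamma(\widehat K_v,N)$, where $\widehat K_v$ is
the complete local field of $B$ at $v$. The last term of (\ref{defc}) is the sum of
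the Tate complexes at the real places.
\end{proof}

\section{D\'evissage of flat group schemes}\label{sec:s}

\begin{theo}\label{structure}
Let $G$ be a flat group scheme of finite type over an arithmetic scheme $X$, and
let $n\geq1$. Then $\un G/n$ is $n$-admissible, and $H^r_c(X,\un G/n)=0$ for
$r>2\dim X+1$. If $nG=0$, the same holds for $\un G$.
\end{theo}

The proof needs four lemmas. We begin with the construction on which they rest.
Assume that $X$ is reduced. Let $j:V\to X$ be an affine open subset, not
necessarily dense, and $I$ the radical ideal of $Z=X\setminus V$. The map
$I\to j_*\calo_V$ is injective, hence so is $I\calo_Y\to j_*\calo_{Y_V}$ for $Y$
flat over $X$. For $a\in\calo(V)$, the sheaf $(aI+I)/I$ is coherent and supported
on $Z$. So there is an integer $c$ with
\begin{equation}\label{denom}
aI^{m+c}\subset I^m\quad\text{for all }m\geq1.
\end{equation}

A \emph{pointed $V$-scheme} is a $V$-scheme $T$ of finite type with a section that
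factors through an affine open subset $T^0$. Choose \emph{coordinates}, that is,
such a $T^0$ and a closed immersion $x=(x_1,\dots,x_r):T^0\to\mathbf A^r_V$ sending
the section to the origin. For $m\geq1$ and $Y\in X_{\rm fl}$, let $T^{[m]}(Y)$ be
the set of $s\in T(Y_V)$ for which there is an open neighborhood $Y'$ of $Y_Z$
with
$$s(Y'_V)\subset T^0\quad\text{and}\quad x_i(s)\in\Gamma(Y',I^m\calo_Y)
\text{ for all }i.$$
These conditions are fppf local. So the $T^{[m]}$ form a decreasing sequence of
subsheaves of $j_*T$ on $X_{\rm fl}$. Two such sequences are \emph{cofinal} if
every term of each contains a term of the other.

\begin{lem}\label{germs}
\hfill
\begin{enumerate}
\item For a pointed morphism $\phi:T_1\to T_2$ there is $c$ with
$\phi(T_1^{[m+c]})\subset T_2^{[m]}$ for all $m\geq 1$. In particular $(T^{[m]})$ is
independent of the coordinates up to cofinality.
\item If $T$ is a group scheme pointed by its zero section, $T^{[m]}$ is a subgroup
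for large $m$.
\item Suppose that $T$ is the restriction of an $X$-scheme $\mathcal T$ of finite
type with a section $t$. Then the sheaves
$\mathcal T(I^m):Y\mapsto\{s\in\mathcal T(Y):s\equiv t\bmod I^m\}$ embed in
$j_*T$ and are cofinal with the $T^{[m]}$.
\end{enumerate}
\end{lem}

\begin{proof}
1. The open set $T_1^0\cap\phi^{-1}(T_2^0)$ contains a principal open set
$\{1+h(x)\neq0\}$, where $h$ is a polynomial over $\calo(V)$ without constant
term. On it the coordinates of $\phi$ have the form $b(x)/(1+h(x))^e$, where $b$ has
no constant term. Choose $c$ satisfying (\ref{denom}) for all coefficients of $h$
and of the $b$. If all $x_i(s)$ lie in $I^{m+c}$, then $h(x(s))$ and $b(x(s))$ lie in
$I^m$, and $1+h(x(s))$ is invertible near $Y_Z$.

2. Let $\sigma$ be the group law and $(x,x')$ the coordinates on $T^0\times T^0$.
The function $x_i\circ\sigma-x_i-x'_i$ vanishes on both axes, so it can be written as
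above with $b\in(x)\cap(x')=(x)(x')$. Likewise $x_i\circ[-1]+x_i$ has numerator in
$(x)^2$. On sections of $T^{[m]}$ these functions take values in $I^{2m-c}$ for some
fixed $c$, and $2m-c\geq m$ for large $m$.

3. By 1 we may work on the members of a finite open cover of $X$. So assume that
$X$ is affine and that $t$ factors through an affine open subset $\mathcal T^0$, and
use coordinates defined over $X$. A section of $\mathcal T(I^m)$ maps a
neighborhood of $Y_Z$ into $\mathcal T^0$, with coordinates in $I^m$. These
coordinates are determined by their restriction to $Y_V$. Conversely let
$s\in T^{[m]}(Y)$. The equations of $\mathcal T^0$ have no constant term, so their
values at $x(s)$ lie in $I\calo_{Y'}$. These values vanish over $V$, hence are
zero. So $s$ extends to $Y$, and $\mathcal T(I^m)=T^{[m]}$.
\end{proof}

Now fix a generic point $\eta$ of $X$, with residue field $\kappa$. We say that a
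property holds \emph{for small $V$} if it holds for all affine neighborhoods $V$
of $\eta$ contained in some integral one. Data of finite type over $\kappa$ spread
out to $V$ for small $V$, and we keep the same names for them. If $X'\to X$ is
\'etale with $X'$ affine, the construction above also applies to $X'$ and
$V'=V\times_XX'$.

The next lemma is a variant of the implicit function theorem of Tougeron and
Elkik \cite{El}.

\begin{lem}\label{lift}
Let $\phi:E\to T$ be a morphism of schemes of finite type over $X'\times_X\eta$,
compatible with given sections. Suppose that $\phi$ is an \'etale morphism
followed by a torsor (possibly an algebraic space) under an algebraic
$\kappa$-group $H$. Then for small $V$ the following holds over $X'$. For every $m$
there is $m'$ such that every $s\in T^{[m']}(Y)$ lifts to $E^{[m]}$, fppf locally
around each point of $Y_Z$.
\end{lem}

\begin{proof}
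Call $\phi$ \emph{liftable} if the conclusion holds. Composites of liftable maps
are liftable. By Lemma~\ref{germs}, open immersions are liftable, and $\phi$ is
liftable as soon as some $\phi\circ\psi$ is. So we may replace $E$ and $T$ by
neighborhoods of their sections.

Suppose first that $\phi$ is \'etale. By the local structure of \'etale maps, we may
assume that $E\subset T\times\mathbf A^1$ is given by $\sum_kb_kz^k=0$, with $z=0$,
$b_0=0$ and $b_1=1$ along the section. For $m'$ large and $s\in T^{[m']}(Y)$,
Lemma~\ref{germs} shows that, near $Y_Z$, the function $b_0(s)$ lies in $I^m$, while
$b_1(s)-1$ and the $(b_kb_0^{k-1})(s)$ for $k\geq2$ lie in $I$. The polynomial
$$1+b_1(s)w+\sum_{k\geq2}(b_kb_0^{k-1})(s)\,w^k$$
is congruent to $1+w$ modulo $I$. So it has a root $w$ \'etale locally around
$Y_Z$, and $z=b_0(s)w$ is the required lift. A smooth $\phi$ has a pointed section
over a pointed \'etale $T$-scheme, so it is liftable too. This settles
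characteristic zero.

Suppose that $\kappa$ has characteristic $\ell>0$ and that $\phi$ is a torsor under
a group of height one. The algebra of this group is
$\kappa[z_1,\dots,z_r]/(z_i^\ell)$. Identify the fiber of $\phi$ over the section
with the group, and lift the $z_i$ to functions on $E$. Since $\ell$-th powers
vanish in the augmentation ideal, each $z_i^\ell$ is invariant. It is thus a
function $a_i$ on $T$, zero along the section. By Nakayama's lemma and a comparison
of ranks, $\calo_E=\calo_T[z_1,\dots,z_r]/(z_i^\ell-a_i)$ near the section. Let
$f_\alpha$ be generators of $I^m$ on $X'$. For $m'$ large we can write locally
$a_i(s)=\sum_\alpha f_\alpha^\ell y_{i\alpha}$. Adjoin $\ell$-th roots of the
$y_{i\alpha}$. Then $z_i=\sum_\alpha f_\alpha y_{i\alpha}^{1/\ell}$ is the required
lift, because $\ell=0$ on $V$.

In general, let $H_a\subset H$ be the kernel of the $a$-th power of Frobenius. For
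$a$ large, $H/H_a$ is smooth \cite[VII$_{\rm A}$, 8.3]{SGA3}. Since $H_a$ is
infinitesimal, its action on the torsor lifts uniquely along the \'etale map to a free
action on $E$. This gives a factorization by schemes
$$E\to E/H_1\to\dots\to E/H_a\to T.$$
The last map is smooth, and the others are torsors under groups of height at most one.
\end{proof}

For an algebraic $\kappa$-group $H$ and small $V$, let $H^\flat$ be the pro-object
$(\un{H^{[m]}})_{m\gg0}$ of $D(X)$. It depends on $V$, and it is functorial in $H$.

\begin{lem}\label{flat}
Each of the following assertions holds for small $V$.
\begin{enumerate}
\item An exact sequence $0\to H'\to H\to H''\to0$ of algebraic $\kappa$-groups gives
a fiber sequence $H'^\flat\to H^\flat\to H''^\flat$.
\item One has $\Ga^\flat=(I^m)_m$. If $H$ is finite \'etale, $H^\flat$ is the \'etale
sheaf $H$ on $V$ extended by zero.
\item Suppose that $\kappa$ has characteristic $p$, and let $\kappa'/\kappa$ be finite
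separable. Then $(\Res_{\kappa'/\kappa}\mu_p)^\flat\cong W^\flat[-1]$ for a unipotent
$\kappa$-group $W$, which is zero if $\kappa$ is perfect.
\end{enumerate}
\end{lem}

\begin{proof}
1. Use on $H'$ the coordinates of $H$. Then $H'^{[m]}$ is the kernel of
$H^{[m]}\to j_*H''$. The images of these maps are cofinal with the $H''^{[m]}$: this
follows from Lemmas~\ref{germs} and~\ref{lift} near $Z$, and from the surjectivity
of $H\to H''$ over $V$.

2. Use the standard coordinate on $\Ga$. In the \'etale case, take for $T^0$ the zero
section.

3. Let $X_1$ be the normalization in $\kappa'$ of the closure of $\eta$, and
$\pi_1:X_1\to X$ the resulting finite map. Let $\pi_2:X_2=X_1\to X$ be the
composite of $\pi_1$ with the absolute Frobenius. Put
$$R_1=\Res_{\kappa'/\kappa}\Gm\subset R_2=\Res_{\kappa'^{1/p}/\kappa}\Gm,
\qquad W=R_2/R_1.$$
(This quotient is the companion group of $\mu_p$ in the terminology of \cite{BO2};
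its use goes back to Hoobler and to \cite{AM}.) The algebras
$\kappa'\otimes_\kappa\ov\kappa$ and $\kappa'^{1/p}\otimes_\kappa\ov\kappa$ have the same
reduction, so $W$ is unipotent.

For $Y\in X_{\rm fl}$ and $i=1,2$, put $Y_i=Y\times_XX_i$, and let $A_{i,m}(Y)$ be the
group of units on $Y_i$ congruent to $1$ modulo $I^m$. Choose a basis $(e_\alpha)$
of $\pi_{i*}\calo_{X_i}$ over $V$, and take as coordinates of a unit $y$ those of
$y-1$. The coherent sheaves $\sum Ie_\alpha$ and $\pi_{i*}\calo_{X_i}$ agree over $V$,
so a power of $I$ multiplies each into the other. Hence $(A_{i,m})$ is cofinal with
$(R_i^{[m]})$. The higher direct images of $\Gm$ under a finite map vanish \'etale
locally, and units on $Y_i$ modulo $I^m$ lift \'etale locally on $Y$. Therefore
$\un{A_{i,m}}$ is just the restriction of $A_{i,m}$ to $X_{\rm rp}$, in degree zero.

For $Y\in X_{\rm rp}$, the relative Frobenius $Y_1\to Y_2$ is an isomorphism. It
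identifies $A_{2,m}(Y)$ with the units on $Y_1$ congruent to $1$ modulo the
Frobenius power $(I^m\calo_{Y_1})^{[p]}$. It also identifies the inclusion
$A_{1,m}\to A_{2,m}$ with the $p$-th power map. Frobenius powers are cofinal with
ordinary powers, so $R_1^\flat\to R_2^\flat$ is isomorphic to
$p:R_1^\flat\to R_1^\flat$. By 1, the cone of the first map is $W^\flat$, and the
fiber of the second is $(\Res_{\kappa'/\kappa}\mu_p)^\flat$.
\end{proof}

We return to the group $G$. In the first two parts of the next lemma, $X$ need not
be reduced.

\begin{lem}\label{closed}
Let $i:X_0\to X$ be a closed subscheme with ideal $J$, and $G_0=G\times_XX_0$.
\begin{enumerate}
\item One has $\un{i_*G_0}=Ri_*\un{G_0}$.
\item If $J^2=0$, the fiber of $\un G\to Ri_*\un{G_0}$ is concentrated in degrees $0$
and $1$, and its cohomology sheaves are coherent.
\item Suppose that $X$ is reduced, and let $i_m:Z_m\to X$ be defined by $I^m$. For
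small $V$ there is a fiber sequence of pro-objects
$$(G_\eta)^\flat\to\un G\to(Ri_{m*}\un{G_{Z_m}})_m .$$
\end{enumerate}
\end{lem}

\begin{proof}
We use two facts about a strictly henselian local $X$-algebra $A$. First,
$H^q(A,G)=0$ for $q\geq2$. Indeed, by a limit argument we may assume $A$ excellent.
By \cite[Cor.~3.4]{To} the group is then unchanged on passing to the residue field.
Over a separably closed field it vanishes for smooth groups and for finite groups,
hence for all algebraic groups. Second, $G$-torsors over any quotient of $A$ lift
to $A$, because the classifying stack $\mathbf BG$ is algebraic and smooth over
$X$.

1. By these facts, a class in $H^q(Y\times_XX_0,G)$ with $q\geq2$ vanishes \'etale
locally on $Y$. A class in $H^1$ lifts \'etale locally to a torsor on $Y$, so it
vanishes fppf locally on $Y$.

2. The same facts show that the fiber lies in degrees $0$ and $1$. Its two cohomology
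sheaves classify the automorphisms and the isomorphism classes of deformations
of the trivial torsor. By \cite[VII.2.4]{Il} they are the pullbacks of
$\mathcal Ext^q_{\calo_{X_0}}(\ell_{G_0},J)$ for $q=0,1$, where $\ell_{G_0}$ is the
co-Lie complex, a perfect complex. These identifications are functorial in $G$ and
compatible with products, so they respect the group laws.

3. The kernels $G(I^m)$ of $G\to i_{m*}G_{Z_m}$ are cofinal with the $G_\eta^{[m]}$, by
Lemma~\ref{germs}. In view of 1, it remains to show that the cokernels form a zero
pro-object. That is, given $m$ we need $m'\geq m$ such that every
$a\in G(Y\times_XZ_{m'})$ is congruent modulo $I^m$ to a section of $G$, fppf
locally on $Y$.

Choose a smooth surjection $T\to\mathbf BG$ from a scheme of finite type. The
corresponding torsor $\mathcal P=T\times_{\mathbf BG}X$ is an algebraic space, smooth
and surjective over $X$. Choose an \'etale surjection $E\to\mathcal P$ from a scheme
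of finite type. The question is \'etale local on $X$, so we may work over an affine
\'etale $X$-scheme $X'$ over which $E$ has a section $e$. Let $t$ be its image in
$T$. Apply Lemma~\ref{lift} to $E\to T$, together with Lemma~\ref{germs}.3. For
small $V$ we get $m'\geq m$ such that sections of $T(I^{m'})$ lift to $E(I^m)$,
fppf locally around $Y_Z$.

Let $a\in G(Y\times_XZ_{m'})$. Since $\mathcal P$ is smooth, the point $a\cdot e$ lifts
to some $w\in\mathcal P(Y)$, \'etale locally around $Y_Z$. The image of $w$ in $T$ is
congruent to $t$ modulo $I^{m'}$, so it lifts fppf locally to $w'\in E(I^m)$. The
points $w$ and $w'$ of $\mathcal P$ lie over the same point of $T$. Hence
$w=a'\cdot w'$ for a section $a'$ of $G$, and $a'\equiv a$ modulo $I^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{structure}]
If $nG=0$, then $\un G$ is a direct factor of $\un G/n$. Moreover $\un G/n$ is an
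iterated extension of objects $\un G/p$ with $p\mid n$. So it is enough to treat
$\un G/p$.

Put $\delta=\dim X$ and fix a compactification of $X$. Let $\mathcal Q$ be the
Verdier quotient of $D(X)$ by the $p$-admissible objects. Say that a pro-object $F$
of $D(X)$ has \emph{level $\leq a$} if its image in $\mathrm{Pro}(\mathcal Q)$ is
zero and the pro-groups $H^r_c(X,F)$ are zero for $r>a$. This property is stable
under extensions, direct factors and the shift $[1]$. The shift $[-1]$ raises the
bound by one. A constant pro-object vanishes in $\mathrm{Pro}(\mathcal Q)$ exactly
when it is $p$-admissible. So we must show that $\un G/p$ has level
$\leq2\delta+1$.

An object $M$ of type (C) has level $\leq\delta$. Indeed, by
Proposition~\ref{compact}, $H^r_c(X,M)$ is the limit of the finite groups
$H^r(\ov X,I_\infty^m\ov M)$, where $I_\infty$ defines $\ov X\setminus X$, and we may
take $\ov M$ supported in dimension $\leq\delta$. An object of type (E) has level
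$\leq2\delta+1$. To see this, stratify $X$ by integral schemes and push forward
with compact support to $\spec\Z$. A flat stratum has fibers of dimension
$\leq\delta-1$, and $H^r_c(\spec\Z,-)$ vanishes on constructible sheaves for $r>3$
\cite[II.3.1]{Mi}. Any other stratum lies over a finite field, which has
cohomological dimension one.

By noetherian induction, assume the theorem for the restriction of $G$ to every
closed subscheme $X_0\neq X$. Direct image along $i:X_0\to X$ preserves the
generators and commutes with completion, hence with $R\Gamma_c$. So
$Ri_*\un{G_0}/p$ has level $\leq2\delta+1$.

If $X$ is not reduced, choose $J\neq0$ with $J^2=0$. By Lemma~\ref{closed}.2, the fiber
of $\un G/p\to Ri_*\un{G_0}/p$ is an iterated extension of objects of type (C) placed
in degrees $\leq1$. It has level $\leq\delta+1$, and we are done.

Suppose that $X$ is reduced. By Lemma~\ref{closed}.3, it suffices to show that
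$H^\flat/p$ has level $\leq2\delta+1$ for small $V$, where $H=G_\eta$. By
Lemma~\ref{flat}.1, $H^\flat/p$ is an extension of $(H/pH)^\flat$ by
$(\ker p)^\flat[1]$. We are reduced to the following claim: \emph{if $H$ is an
algebraic $\kappa$-group killed by $p$, then $H^\flat$ has level $\leq2\delta+1$ for
small $V$.}

If $p$ is invertible in $\kappa$, then $H$ is finite \'etale and $H^\flat$ is of type (E)
for small $V$. Suppose that $\kappa$ has characteristic $p$. Then $H$ is affine, since
it has no non zero abelian subquotient over $\ov\kappa$. So it is an extension of a
unipotent group by a group of multiplicative type \cite[IV, \S3, 1.1]{DG}, and we
treat these separately.

The ideals $I^m$ are of type (C), so $\Ga^\flat$ has level $\leq\delta$. A unipotent
group has a filtration whose quotients are closed subgroups of $\Ga$. Each of these
is $\Ga$ or the kernel of an isogeny $\Ga\to\Ga$ \cite[IV, \S2]{DG}. Hence $H^\flat$
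has level $\leq\delta+1$ for every unipotent $H$.

Finally let $H$ be of multiplicative type. Take a finite Galois extension of
$\kappa$ splitting $H$, and let $\kappa'$ be the fixed field of a Sylow
$p$-subgroup of its Galois group. Since $[\kappa':\kappa]$ is prime to $p$, the
group $H$ is a direct factor of $\Res_{\kappa'/\kappa}H_{\kappa'}$. Since a
$p$-group acts unipotently on an $\F_p$-vector space, the latter is an iterated
extension of copies of $\Res_{\kappa'/\kappa}\mu_p$. By Lemma~\ref{flat}.3, $H^\flat$
has level $\leq\delta+2$, which suffices if $\delta\geq1$. If $\delta=0$, then
$\kappa$ is finite, so $W=0$ and $H^\flat=0$.
\end{proof}

\section{Topology and finiteness}\label{sec:t}

For a profinite set $S$, the scheme $\ov X\times S$ is an object of
$\ov X_{\rm rp}$. Replacing $\ov X$ by $\ov X\times S$ in (\ref{defc}) defines groups
$H^r_c(X\times S,F)$. Restricted to extremally disconnected $S$, they form a
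condensed abelian group in the sense of \cite{Sch}.

\begin{prop}\label{topology}
Let $F\in D(X)$ be $n$-admissible. Then this condensed group is represented by a
profinite group, which gives $H^r_c(X,F)$ a profinite topology. If $X_p$ is proper
over $\F_p$ for all $p\mid n$, then $H^r_c(X,F)$ is finite.
\end{prop}

\begin{proof}
Profinite groups are stable under kernels, cokernels and extensions among
condensed abelian groups. For extensions, note that a torsor under a compact
Hausdorff group over a compact Hausdorff space is quasi-compact and quasi-separated,
hence compact Hausdorff \cite[Th.~2.16]{Sch}. It is totally disconnected if the
group and the base are. So it is enough to treat the generators.

In type (E), we get the locally constant functions from $S$ to the modified \'etale
cohomology group with compact support. That group is finite, by the
constructibility of direct images with compact support and \cite[II.3.1]{Mi}.

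In type (C), the Tate term vanishes. The groups $A_m=H^r(\ov X,I^m\ov M)$ are
finite, so the systems $C(S,A_m)$ of continuous maps satisfy the Mittag-Leffler
condition. Thus $H^r_c(X\times S,M)=C(S,\varprojlim A_m)$. If $X_p$ is proper, it is
closed in $\ov X$. We may then take $\ov M=u_*M$, and the system $(A_m)$ is constant.
\end{proof}

The proof of Proposition~\ref{compact}.3 compares sheaves on $\ov X_{\rm rp}$, so
the topology is also independent of the compactification. Together with
Theorem~\ref{structure}, this proves the first part of Theorem~\ref{main}.

\begin{cor}
Let $X$ be proper over $\Z$, and $G$ a flat $X$-group scheme of finite type. For all
$r$ and all $n\geq1$, multiplication by $n$ on $H^r_{\rm fppf}(X,G)$ has finite kernel
and cokernel. In particular $H^r_{\rm fppf}(X,G)$ is finite if $G$ is finite and flat.
\end{cor}

\begin{proof}
The groups $H^r(X,F)$ are finite for $F$ of type (C) or (E), hence for $F=\un G/n$.
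\end{proof}

For $G$ finite and $X$ projective over a finite field, this is the result of
\cite{BO} quoted in the introduction.

\section{Proof of Theorem \ref{main} in the function field case}\label{sec:f}

We first define the pairing, for $B$ of either kind. Put
$\ov P=\mathbf P^{d-1}_B$, with projection $q:\ov P\to B$ and hyperplane class $h$,
and put $\K=\Q/\Z(d)\in D(\ov P)$. By (S1), the powers of $h$ give
$$Rq_*\K=\bigoplus_{a=0}^{d-1}\Q/\Z(d-a)[-2a].$$
Projection on the last summand defines the trace
$$\tr:H^{2d+1}_c(\ov P,\K)\to H^3_c(B,\Q/\Z(1))\to H^3_c(B,\Gm)=\Q/\Z .$$
Let $\gamma:X\to\ov P$ be the composite of $g$ with the inclusion of $P$. By
construction, $R\Gamma_c(X,F)=R\Gamma_c(\ov P,\gamma_!F)$ and
$g_!F=(\gamma_!F)|_P$. Composition followed by the trace gives the Yoneda pairing
\begin{equation}\label{pairing}
H^r_c(X,F)\times\Ext^{2d+1-r}_{\ov P}(\gamma_!F,\K)\to\Q/\Z .
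\end{equation}
By Theorem~\ref{structure}, the second part of Theorem~\ref{main} is a special case
of the following statement.

\begin{theo}\label{duality}
Let $F\in D(X)$ be admissible.
\begin{enumerate}
\item Restriction $\Ext^s_{\ov P}(\gamma_!F,\K)\to\Ext^s_P(g_!F,\K)$ is bijective for
all $s$.
\item The pairing {\rm(\ref{pairing})} identifies the topological group $H^r_c(X,F)$
with the Pontryagin dual of the discrete group $\Ext^{2d+1-r}_{\ov P}(\gamma_!F,\K)$.
\end{enumerate}
\end{theo}

We need a lemma on coherent sheaves. Let $Q$ be a smooth projective variety of
dimension $e$ over a finite field $k$ of characteristic $p$, and put
$\omega=\Omega^e_Q$. Then $Q_{\rm rp}$ is Kato's relatively perfect site. On it, the
Cartier operator gives an exact sequence
$$0\to\nu(e)\to\omega\xrightarrow{C-1}\omega\to0 .$$
Kato's theorem (\cite[Th.~3.2 and 4.3]{K1}, see also \cite[\S2]{KS}) says that for
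every vector bundle $M$, the connecting map $\omega\to\nu(e)[1]$ induces an
isomorphism
\begin{equation}\label{kato}
\mathcal Hom_{\calo}(M,\omega)\xrightarrow{\sim}R\mathcal Hom_{\F_p}(M,\nu(e)[1]).
\end{equation}

Call an object of $Q_{\rm rp}$ \emph{pro-smooth} if it is Zariski locally the limit of
a sequence of smooth affine $k$-schemes. Call a complex $\cale$ of
$\calo_Q$-modules \emph{countable} if it is bounded and its cohomology sheaves are
quasi-coherent and locally countably generated. For such an $\cale$, let
$\cale^\vee\in D(Q)$ be $Y\mapsto R\Hom_{\calo_Y}(\cale_Y,\calo_Y)$.

\begin{lem}\label{coherent}
Let $\mathcal C\in D(Q)$. Suppose that the fiber of $p:\mathcal C\to\mathcal C$,
restricted to pro-smooth objects, is isomorphic to $\nu(e)[e+1]$. Then there is a
morphism $\theta:\omega[e]\to\mathcal C$ with the following properties.
\begin{enumerate}
\item For $Q'\subset Q$ open and $\cale$ countable, evaluation followed by $\theta$
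gives an isomorphism
$R\Gamma(Q',\cale\otimes\omega[e])\to R\Hom_{Q'}(\cale^\vee,\mathcal C)$.
\item The image of $\theta:H^e(Q,\omega)\to H^0(Q,\mathcal C)$ is the subgroup of
elements killed by $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $M$ be a vector bundle on $Q'$, or the countable product $\Ga^{\mathbf N}$. A
vector bundle is represented on $Q'_{\rm rp}$ by its relative perfection. This is
the limit of its iterated Weil restrictions along Frobenius \cite[\S1]{K1}, which
are smooth and affine over $Q'$. So all powers $M^a$ are represented by pro-smooth
objects. The Breen--Deligne resolution \cite[Th.~4.5]{Sch} resolves $M$ functorially by
finite sums of sheaves $\Z[M^a]$. Hence $R\Hom(M,-)$ and its $\F_p$-linear version
can be computed on the subsite of pro-smooth objects. We obtain, functorially in $M$
and $Q'$,
$$R\Hom_{Q'}(M,\mathcal C)=R\Hom_{Q',\F_p}(M,\fib(p))
=R\Hom_{Q',\F_p}(M,\nu(e)[e+1]).$$
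For $M=\omega$ and $Q'=Q$, the connecting map defines $\theta$.

1. By Mayer--Vietoris we may assume $Q'=\spec R$. Since $R$ is regular of finite
dimension, $\cale$ is represented by a bounded complex of countably generated
projective modules. So it suffices to treat $\cale=R^{(\mathbf N)}$, for which
$\cale^\vee=\Ga^{\mathbf N}$. The cohomology of $\nu(e)$ commutes with filtered
colimits of rings. The Breen--Deligne resolution therefore gives
$$R\Hom_{\F_p}(\Ga^{\mathbf N},\nu(e))=\varinjlim_mR\Hom_{\F_p}(\Ga^m,\nu(e)),$$
and we conclude by (\ref{kato}).

2. The map $H^e(Q,\omega)\to H^{e+1}(Q,\nu(e))$ is onto because
$H^{e+1}(Q,\omega)=0$. Its target is $H^0(Q,\fib(p))$, which maps onto the subgroup
in question.
\end{proof}

\begin{prop}\label{theta}
Let $i:Q\to\ov P$ be the identity if $B$ is a curve, and the fiber over a closed
point of $B$ in the number field case. There is a morphism
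$\theta:i_*\omega[e]\to\K[2d+1]$ such that:
\begin{enumerate}
\item for $P\subset\ov P$ open and $\cale$ countable, $\theta$ induces an isomorphism
$$R\Gamma(Q\cap P,\cale\otimes\omega[e])\to R\Hom_P(i_*\cale^\vee,\K[2d+1]);$$
\item the map $\tr\circ\theta:H^e(Q,\omega)\to\Q/\Z$ is not zero.
\end{enumerate}
\end{prop}

\begin{proof}[Proof when $B$ is a curve]
Here $e=d$. By (S1) and (S3), Lemma~\ref{coherent} applies to
$\mathcal C=\K[2d+1]$, which gives 1. By the Kummer sequence, some
$\beta\in H^3(B,\mu_p)$ has image $1/p$ in $H^3(B,\Gm)$. The class
$h^{d-1}\cup\beta$ is killed by $p$ and has trace $1/p$, which gives 2.
\end{proof}

The number field case of Proposition~\ref{theta} is proved in
section~\ref{sec:n}. The following argument applies in both cases.

\begin{proof}[Proof of Theorem~\ref{duality}]
We first prove assertion 1, and assertion 2 for the underlying abstract groups. By
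the five-lemma, it is enough to treat the generators.

\emph{Type} (E). By Proposition~\ref{compact}, $\gamma_!F$ is the extension by zero of
a bounded constructible $p$-torsion complex $L$ on $P[1/p]$. Both Ext groups in 1 are
the \'etale group $\Ext^s_{P[1/p]}(L,\Q_p/\Z_p(d))$. Let $L'$ be the direct image of
$L$ with compact support on $B[1/p]$. Poincar\'e duality for $q$
\cite[XVIII]{SGA4}, whose trace sends $h^{d-1}$ to $1$, identifies (\ref{pairing}) with
$$H^r_c(B[1/p],L')\times\Ext^{3-r}_{B[1/p]}(L',\Gm)\to\Q/\Z .$$
This pairing of \'etale groups is perfect by the Artin--Verdier Theorem
\cite[II.3.1]{Mi}.

\emph{Type} (C). After filtering $M$, we may assume that it is a coherent sheaf on
$X_Q=X\times_{\ov P}Q$, for some $Q$ as in Proposition~\ref{theta}. Choose a
compactification $\ov\gamma:\ov X\to\ov P$ and a coherent extension $\ov M$ of $M$ to
$\ov X_Q$. The complexes $M_m=R\ov\gamma_*(I^m\ov M)$ are perfect on $Q$, with
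amplitude bounded independently of $m$. So
$$\cale=\varinjlim_mR\mathcal Hom_{\calo_Q}(M_m,\calo_Q)$$
is countable, and Proposition~\ref{compact} gives $\gamma_!M=i_*\cale^\vee$.

By Grothendieck duality for $\ov X_Q\to Q$ and Deligne's formula \cite[Prop.~4]{De},
we have $\cale=R\gamma_{Q*}R\mathcal Hom(M,\gamma_Q^!\calo_Q)$, where
$\gamma_Q:X_Q\to Q$ is induced by $\gamma$. This map factors through $Q\cap P$, so
$\cale\otimes\omega$ has the same cohomology on $Q$ and on $Q\cap P$. By
Proposition~\ref{theta}.1, this proves 1. The same proposition identifies
(\ref{pairing}) with
$$\varprojlim_mH^r(Q,M_m)\times\varinjlim_m\Ext^{e-r}_{\calo_Q}(M_m,\omega)
\to H^e(Q,\omega)\xrightarrow{\tr\circ\theta}\Q/\Z .$$
For each $m$, the first arrow is Serre duality, a perfect pairing of finite
dimensional vector spaces over the field of constants $k\cong H^e(Q,\omega)$. Its
composite with any non zero character of $k$ is a perfect pairing of finite groups.
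We conclude by Proposition~\ref{theta}.2 and passage to the limit.

\emph{Topology.} An element of the Ext group gives maps
$H^r_c(X\times S,F)\to H^{2d+1}_c(\ov P\times S,\K)$, functorial in $S$. By (S1), the
target is the group of locally constant functions from $S$ to
$H^{2d+1}_c(\ov P,\K)$. Here we use that Tate cohomology commutes with filtered
colimits of uniformly bounded complexes. So each Ext class defines a continuous
character of $H^r_c(X,F)$. The bijection in 2 is therefore a continuous map of
profinite groups, hence a homeomorphism.
\end{proof}

\section{The number field case}\label{sec:n}

It remains to prove Proposition~\ref{theta} when $Q$ is the fiber of $\ov P$ at a
finite place $v$ above $p$. Now $e=d-1$. Let $\calo_v$ be the completed local ring of
$B$ at $v$, and $\pi$ a uniformizer. We may replace $\K$ by its $p$-primary part.

Let $Y_0$ be an affine object of $Q_{\rm rp}$ lying over an affine open subset of
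$\ov P$. It is flat over $Q$ with zero relative cotangent complex, so it has a unique
flat deformation over each $\ov P\otimes\calo_v/\pi^m$. Let $\widetilde Y_0$ be the
spectrum of the limit of their coordinate rings; this is Kato's \emph{canonical
lifting}. It is flat over $\ov P$ by \cite[Tag 0912]{SP}. Its relative Frobenius
modulo $p$ is a map of flat modules that is bijective modulo a nilpotent ideal, so
$\widetilde Y_0\in\ov P_{\rm rp}$. Deformation theory also gives
$$\Hom_{\ov P}(\widetilde Y_0,Y)=\Hom_Q(Y_0,Y_Q)$$
for $Y\in\ov P_{\rm rp}$ affine, and shows that the canonical lifting of $Y_Q$ is the
$v$-adic completion of $Y$.

Thus reduction $Y\mapsto Y_Q$ has a fully faithful left adjoint. It follows that
$i_*$, which is composition with reduction, is fully faithful on presheaves of
complexes. Hence $i_*:D(Q\cap P)\to D(P)$ is fully faithful for every open $P$.

Put $\K_Q(Y_0)=R\Gamma_{Y_0}(\widetilde Y_0,\K)$. By (S2), its restriction to the small
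\'etale site of $Y_0$ is $Ri^!(\K|_{\widetilde Y_0})$, so $\K_Q\in D(Q)$. By (S2) again,
$i_*\K_Q$ is the complex $Y\mapsto R\Gamma_{Y_Q}(Y,\K)$. Therefore, for every
$F\in D(Q\cap P)$,
\begin{equation}\label{adj}
R\Hom_P(i_*F,\K)=R\Hom_P(i_*F,i_*\K_Q)=R\Hom_{Q\cap P}(F,\K_Q).
\end{equation}

The following purity statement is essentially the computation of the top nearby
cycles in \cite{KS}. We include the argument in the form that we need.

\begin{lem}\label{purity}
On pro-smooth objects, the fiber of $p$ on $\K_Q$ is isomorphic to
$\nu(d-1)[-d-1]$.
\end{lem}

\begin{proof}
Let $Y_0=\varprojlim Y_{0,a}$ be the limit of a sequence of smooth affine schemes
over the residue field. By \cite{El}, each $Y_{0,a}$ lifts to a smooth affine
$\calo_v$-scheme. Let $Y_a$ be its henselization along the special fiber. By
\cite{El} again, the transition maps lift to the $Y_a$. So does the map to $Q$, once we
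discard finitely many indices. The limit $Y_\infty$ is flat over $\calo_v$ with
special fiber $Y_0$. By the fiberwise criterion its reductions modulo $\pi^m$ are flat
over those of $\ov P$, so its completion is $\widetilde Y_0$. By (S1) and (S2), the
complex to be computed on the small \'etale site of $Y_0$ is the colimit of the
pullbacks of the $Ri^!\Z/p(d)_{Y_a}$.

Let $j$ denote the inclusion of the generic fiber. By \cite[Th.~1.8]{BM2}, on $Y_a$ the
complex $\Z/p(d)$ is the Tate twist of Schneider and Sato \cite{Sa}. That is, it is
the fiber of the residue map
$$\tau_{\leq d}Rj_*\mu_p^{\otimes d}\to i_*\nu(d-1)[-d].$$
Thus $R^{s+1}i^!\Z/p(d)$ is zero for $s<d$, is $\nu(d-1)$ for $s=d$, and is
$i^*R^sj_*\mu_p^{\otimes d}$ for $s>d$.

We show that the last sheaves vanish in the colimit. For this we may adjoin a
$p$-th root of unity to $\calo_v$, since the degree of that extension is prime to
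$p$. By Bloch and Kato \cite[Cor.~1.4.1]{BK}, the sheaf then has a functorial
filtration of length independent of $a$, whose quotients are subsheaves of
$\Omega^s_{Y_{0,a}}\oplus\Omega^{s-1}_{Y_{0,a}}$. The colimit of the
$\Omega^t_{Y_{0,a}}$ is $\Omega^t_{Y_0}=\Omega^t_Q\otimes\calo_{Y_0}$, which is zero for
$t\geq d$. This gives the vanishing for $s>d$.

Finally we check that the isomorphism does not depend on the choices. Up to a fixed
sign, it sends $d\log y_1\wedge\dots\wedge d\log y_{d-1}$ to the boundary of the symbol
$\{\pi,\widetilde y_1,\dots,\widetilde y_{d-1}\}$, for any lifts $\widetilde y_b$ of the
units $y_b$ to $Y_\infty$. Every unit on $\widetilde Y_0$ is the product of a unit on
$Y_\infty$ and of the $p$-th power of a unit congruent to $1$. So the same formula
holds with arbitrary lifts to $\widetilde Y_0$. It holds likewise over every affine
\'etale $Y_0$-scheme. Since such forms generate $\nu(d-1)$ locally, the isomorphism is
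canonical and functorial in $Y_0$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{theta}]
By Lemma~\ref{purity}, Lemma~\ref{coherent} applies to $\mathcal C=\K_Q[2d+1]$. With
(\ref{adj}), this gives $\theta$ and assertion 1. The map
$H^3_v(B,\Gm)\to H^3_c(B,\Gm)=\Q/\Z$ is an isomorphism by class field theory
\cite[\S\S II.1--II.2]{Mi}. So some $\beta\in H^3_v(B,\mu_p)$ has image $1/p$. The class
$h^{d-1}\cup\beta\in H^{2d+1}_Q(\ov P,\K)=H^0(Q,\mathcal C)$ is killed by $p$ and has
trace $1/p$. Assertion 2 follows from Lemma~\ref{coherent}.2.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\appendix
\section{Appendix: the regular one-dimensional case}

Let $u:U\to B$ be a non empty open subset, and $N$ a finite flat $U$-group scheme
killed by $n$. A class $a\in H^s(U,N^D)$ defines a morphism
$\phi_a:\un N\to\un{\mu_n}[s]$ by cup-product. This gives a homomorphism
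$$\alpha:H^s(U,N^D)\to\Ext^s_U(\un N,\Q/\Z(1)).$$

\begin{prop}
The map $\alpha$ is bijective. Up to sign, it identifies {\rm(\ref{amm})} with the
pairing of Theorem~\ref{main} for $X=P=U$ and $d=1$.
\end{prop}

\begin{proof}
The object $\un{\mu_n}$ is admissible on $B$ by Theorem~\ref{structure}. By
Proposition~\ref{compact}.1, the unique extension of $\alpha(a)$ given by
Theorem~\ref{duality}.1 is
$$u_!\un N\xrightarrow{u_!\phi_a}u_!\un{\mu_n}[s]\to\un{\mu_n}[s]\to\Q/\Z(1)[s].$$
So pairing with $\alpha(a)$ is the composite
$$H^{3-s}_c(U,N)\xrightarrow{\phi_a}H^3_c(U,\mu_n)\to H^3_c(B,\mu_n)\to
H^3_c(B,\Gm)=\Q/\Z .$$
The middle arrow is the one of \cite[Prop.~2.1]{DH}, since both are obtained by
inverting the same excision isomorphism. The composite is thus the Ext form of the
pairing (\ref{amm}), which agrees up to sign with the cup-product by the appendix of
\cite{DH}. Both pairings are perfect, by \cite[Th.~1.1]{DH} and Theorem~\ref{main}.
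Hence $\Hom(\alpha,\Q/\Z)$ is bijective, and so is $\alpha$.
\end{proof}

In particular, the topology of section~\ref{sec:t} on $H^r_c(U,N)$ is the one
defined in \cite[\S3]{DH}.

\end{document}
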